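# The relations between the elliptic derivations are not generated by Pollack's relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The coefficients of the elliptic associator are governed by the Lie algebra $\mathfrak u$ of the elliptic derivations $\epsilon_k$. Pollack found one family of relations in $\mathfrak u$ for each cusp form and each depth $d\ge2$. We prove that these account for a vanishing proportion of a minimal set of relations. The brackets of the zeta derivations with the Pollack relations of odd depth are linearly independent minimal relations with no quadratic part. They give about $n^3/1152$ families in degree $n$, against $n^2/48$ for Pollack's. We also prove that the Lie algebra presented by Pollack's relations grows exponentially faster than $\mathfrak u$. The main tool is a Lie algebra of moulds in vector variables, part of whose homology we compute from the cohomology of $GL_3(\mathbb Z)$ and $GL_4(\mathbb Z)$.

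## §0. Introduction

The coefficients of Enriquez's elliptic associator $A_\tau$ ([En]) are the elliptic multiple zeta values. They satisfy the shuffle and Fay relations studied in [BMS] and [S]. Behind the study of these relations lies the problem of counting the values, and [LMS] reduces this problem, modulo constants, to the study of one Lie algebra.

We work over $\mathbb C$. Let $L={\rm Lie}[a,b]$ and $c=[a,b]$. For even $k\ge0$, let $\epsilon_k$ be the derivation of degree $k$ with $\epsilon_k(a)=ad(a)^k(b)$ and $\epsilon_k(c)=0$. The derivations of degree $0$ that kill $c$ form a copy of $\mathfrak{sl}_2$. For $k\ge4$, $\epsilon_k$ generates an $\mathfrak{sl}_2$-module $E_k\simeq{\rm Sym}^{k-2}$. Let $\mathfrak u$ be the Lie algebra of derivations generated by $E=\bigoplus_{k\ge4}E_k$, let $\mathfrak f$ be the free Lie algebra on $E$, and write
$$\mathfrak u=\mathfrak f/J.$$
By [LMS], the geometric elliptic multiple zeta values form the graded dual of the enveloping algebra $\mathcal U\mathfrak u$, apart from two polynomial generators coming from $\epsilon_0$ and $\epsilon_2$. Thus $J$ determines which iterated Eisenstein integrals are elliptic multiple zeta values. The space of *minimal relations* is
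$$H_2(\mathfrak u)=J/[\mathfrak f,J].$$

We say that a highest weight vector has *type* $(w,d)$ if it generates a copy of ${\rm Sym}^{w-2}$ and has degree $w+2d-2$. We call $d$ its *depth*, and the module it generates a *family*. Let $\mathcal S_w$ be the space of cusp forms of weight $w$ for $SL_2(\mathbb Z)$, and let $s_w$ be its dimension.

For $f\in\mathcal S_w$ and $d\ge2$ there is a relation $r_{f,d}\in J$ of type $(w,d)$, whose quadratic part is given by the periods of $f$. Pollack found these quadratic parts and the first examples ([P]). Baumard and Schneps treated depth 3 ([BS]), and Hain and Matsumoto proved existence in general ([HM]), using Brown's period computations ([B1]). The natural question is whether the $r_{f,d}$ generate $J$.

The zeta derivations $z_3,z_5,\ldots$ normalize $\mathfrak u$, so they act on $H_2(\mathfrak u)$. Our main result concerns this action.

**Theorem A.** *Let $m$ and $d$ run through the odd integers $\ge3$, and let $f$ run through a basis of each $\mathcal S_w$. The classes $z_m\cdot r_{f,d}$ are linearly independent in $H_2(\mathfrak u)$, and their quadratic parts vanish. Consequently, in even degree $n$ there are at least*
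$$\sum_{N\ge6,\ N\ {\rm even}}\Bigl(\frac N2-2\Bigr)s_{n+2-2N}\ \sim\ \frac{n^3}{1152}\tag{0.1}$$
*families of minimal relations independent of Pollack's, which number $\sum_{d\ge2}s_{n+2-2d}\sim n^2/48$.*

The missing relations also change the exponential growth rate. Let $\mathfrak p$ be the quotient of $\mathfrak f$ by the ideal generated by Pollack's families, for any choice of the $r_{f,d}$.

**Theorem B.** *We have*
$$\limsup_n\,(\dim\mathfrak u_n)^{1/n}<1.61<\limsup_n\,(\dim\mathfrak p_n)^{1/n},$$
*and likewise for the enveloping algebras.*

So Pollack's relations overcount the elliptic multiple zeta values by an exponential factor.

It is immediate from [HM] that the $z_m\cdot r_{f,d}$ are relations; what we prove is their independence and minimality. The first bracket of this kind, in degree 20, appears to have been met in the computations of [D2], and we claim no priority for that element. The filtration of §2 is the one used in [P] and [HM]. The passage from moulds to the cohomology of $GL_r(\mathbb Z)$ follows Goncharov's modular complexes ([G]).

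We do not determine $J$ completely. Our results are compatible with the expectation that Pollack's relations generate $J$ once the action of the zeta derivations is allowed. We also leave open Enriquez's conjecture that $\mathfrak{sl}_2$ and the $\epsilon_k$ generate the kernel of $\mathfrak{grt}_{ell}\to\mathfrak{grt}$, which is proved in length three in [CLZ].

**Outline of the article.** In §1 we state the known results that we use. In §2 we attach a mould to each derivation and compute the mould of $z_m$. In §3 we prove a vanishing theorem for the third homology of the Lie algebra of these moulds. Theorems A and B are proved in §4. The calculation in the cohomology of arithmetic groups is given in the Appendix.

## §1. Pollack's relations and the zeta derivations

### §1.1. Pollack's relations

For even $k,l\ge\max(4,d)$, the module $E_k\otimes E_l$ contains, up to a scalar, a unique highest weight vector of depth $d$. Write $[\epsilon_k,\epsilon_l]_d$ for its image in $\Lambda^2E$.

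By [P] and [HM, §25], there are relations $r_{f,d}\in J$ of type $(w,d)$, linear in $f\in\mathcal S_w$, with quadratic part
$$q(r_{f,d})=\sum_{\substack{k+l=w+2d-2\\ \max(4,d)\le k\le l}}\kappa_{k,l,d}\,L(f,k-d+1)\,[\epsilon_k,\epsilon_l]_d .$$
Here the $\kappa_{k,l,d}$ are non-zero constants independent of $f$. We need two consequences.

**(P1)** The map $f\mapsto q(r_{f,d})$ is injective. This is the Eichler–Shimura theorem.

**(P2)** If $f$ is an eigenform, the term $k=4$ is non-zero for $d=2,3,4$, and the term $k=6$ is non-zero for $d=5,6$. Indeed, $L(f,j)\neq0$ for $j=1,2,3$, by the functional equation and the Euler product.

### §1.2. The zeta derivations

Set
$$t=\frac{ad(b)}{e^{ad(b)}-1}(a).$$
The following facts are due to Enriquez, Hain–Matsumoto and Brown ([En], [HM], [B1], [B2]); see also [S1] and [D1]. For each odd $m\ge3$ there is an $\mathfrak{sl}_2$-invariant derivation $z_m$ of degree $2m$, killing $c$, with the following properties.

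**(Z1)** $[z_m,\mathfrak u]\subset\mathfrak u$.

**(Z2)** There is an element $g_m$ of the degree completion of $\mathfrak u$ such that $\sigma_m=z_m+g_m$ satisfies $\sigma_m(t)=[t,\psi_m(t,c)]$. Here $\psi_m(X,Y)$ is a Lie polynomial of degree $m$, equal to $ad(X)^{m-1}(Y)$ plus terms of degree $\ge2$ in $Y$.

**(Z3)** $[z_3,\epsilon_k]$ is the image of a highest weight vector of $[\mathfrak f,\mathfrak f]$ whose quadratic part is a non-zero multiple of $[\epsilon_4,\epsilon_{k+2}]_4$.

Property (Z3) is used only for Theorem B.

Lift $ad(z_m)$ to a homogeneous, $\mathfrak{sl}_2$-equivariant derivation $\tilde z_m$ of $\mathfrak f$. It preserves $J$, and $z_m\cdot r$ denotes the class of $\tilde z_m(r)$ in $J/[\mathfrak f,J]$. Hopf's formula identifies this space with the second homology of the Chevalley–Eilenberg complex $(\Lambda^*\mathfrak u,\partial)$. The identification respects the action of derivations, and $q$ corresponds to the map induced by $\mathfrak u\to\mathfrak u/[\mathfrak u,\mathfrak u]=E$.

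## §2. Moulds in vector variables

### §2.1. The symbol of a derivation

Let $L^1=[L,L]$ and $L^{r+1}=[L^1,L^r]$. The Lie algebra $L^1$ is free, and $L^1/L^2\simeq\mathbb C[x,y]$ via $ad(a)^iad(b)^j(c)\mapsto x^iy^j$. Hence $\bigoplus_rL^r/L^{r+1}$ is the free Lie algebra on $\mathbb C[x,y]$.

Let $P_r$ be the ring of polynomials in $r$ vectors $p_i=(x_i,y_i)$. Embedding the free Lie algebra in the tensor algebra identifies $L^r/L^{r+1}$ with the *alternal* elements of $P_r$. The operators $ad(a)$ and $ad(b)$ become multiplication by $x_1+\cdots+x_r$ and $y_1+\cdots+y_r$.

For alternal $\xi$, let $D_\xi$ be the derivation of this free Lie algebra that commutes with $ad(a)$ and $ad(b)$ and sends $c$ to $[\xi,c]$. The Ihara bracket
$$\{\xi,\eta\}=D_\xi\eta-D_\eta\xi-[\xi,\eta]$$
satisfies $D_{\{\xi,\eta\}}=[D_\xi,D_\eta]$.

**Definition 2.1.** Let $T_r$ be the space of alternal $\xi\in P_r$ of even total degree that are *push-invariant*. This means that
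$$[\xi,c]=\xi(p_1,\ldots,p_r)-\xi(p_2,\ldots,p_{r+1})$$
vanishes when $p_1+\cdots+p_{r+1}=0$. We call $r$ the *rank* of $\xi$. If $\xi$ has polynomial degree $e$, we give it the *degree* $e+2r$.

The space $T=\bigoplus_rT_r$ is closed under the Ihara bracket, because $[\{\xi,\eta\},c]=D_\xi[\eta,c]-D_\eta[\xi,c]$.

When $p_0+\cdots+p_r=0$, we write $\xi\langle p_0,\ldots,p_r\rangle=\xi(p_1,\ldots,p_r)$. Push-invariance says that this function is cyclically invariant. Thus $T_1$ consists of the even polynomials in one vector. Likewise $T_2$ consists of the even, totally antisymmetric polynomials in three vectors of sum zero.

Expanding the Ihara bracket for $f\in T_1$ and $\eta\in T_r$ gives
$$\{f,\eta\}\langle p_0,\ldots,p_{r+1}\rangle=\sum_{i\in\mathbb Z/(r+2)}\bigl(f(p_i)-f(p_{i+1})\bigr)\,\eta\langle p_i+p_{i+1},p_{i+2},\ldots,p_{i-1}\rangle.\tag{2.1.1}$$
Indeed, $D_f\eta$ supplies the terms $1\le i\le r$, and $-D_\eta f-[f,\eta]$ supplies the other two. In particular the constant $1\in T_1$ is central. Therefore
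$$T=\mathbb C1\times T^+,\tag{2.1.2}$$
where $T^+$ is the part of positive polynomial degree.

Let $\mathfrak d$ be the Lie algebra spanned by the derivations of positive even degree that kill $c$. Let $F^r$ be the subspace of those $\delta$ with $\delta(a),\delta(b)\in L^r$. Then $F^1=\mathfrak d$.

**Lemma 2.1.** *For $\delta\in F^r$ there is a unique $\xi\in L^r/L^{r+1}$, called the symbol of $\delta$, such that $\delta(a)\equiv[a,\xi]$ and $\delta(b)\equiv[b,\xi]$ modulo $L^{r+1}$. We have $\delta(L^s)\subset L^{r+s}$ and $[F^r,F^s]\subset F^{r+s}$. The symbol defines an $\mathfrak{sl}_2$-equivariant, degree-preserving injection of Lie algebras ${\rm gr}_F\,\mathfrak d\to T$.*

**Proof.** The identity $\delta(c)=0$ gives $(\sum y_i)\,\delta(a)=(\sum x_i)\,\delta(b)$ in $P_r$. The two linear forms are coprime and symmetric, so $\xi$ exists, is unique and is alternal.

Lift $\xi$ to $L^r$ and set $\delta'=\delta+ad(\xi)$. Then $\delta'(a),\delta'(b)\in L^{r+1}$ and $\delta'(c)=[\xi,c]$. It follows that $\delta'$ maps $L^s$ to $L^{r+s}$ and induces $D_\xi$ on the associated graded. The identity $[\xi,c]=[\delta'a,b]+[a,\delta'b]$ shows that $\xi$ is push-invariant.

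If $\gamma\in F^s$ has symbol $\eta$, then
$$[\delta,\gamma]=[\delta',\gamma']-ad\bigl(\delta'\eta-\gamma'\xi-[\xi,\eta]\bigr).$$
The first term maps $a$ and $b$ into $L^{r+s+1}$, so $[\delta,\gamma]$ has symbol $\{\xi,\eta\}$. ◇

The symbol of $\epsilon_k$ is $x^{k-2}$, so the symbol identifies $E$ with $T_1^+$. Consequently
$$\mathfrak u\cap F^2=[\mathfrak u,\mathfrak u],\qquad{\rm gr}^2_F\,\mathfrak u=\{T_1,T_1\}.\tag{2.1.3}$$
The module $T_1$ is a multiplicity-free sum of irreducible modules whose invariant bilinear forms are symmetric. Hence $\Lambda^2T_1$ has no invariants, and
$$\{T_1,T_1\}^{\mathfrak{sl}_2}=0.\tag{2.1.4}$$

### §2.2. The symbol of $z_m$

**Lemma 2.2.** *The derivation $z_m$ lies in $F^2$, and its symbol $\theta_m\in T_2$ is a non-zero multiple of $(x_1y_2-y_1x_2)^{m-2}$.*

**Proof.** An invariant polynomial in one vector is constant, so $z_m\in F^2$. An invariant polynomial in two vectors is a polynomial in their determinant. It remains to show that $\theta_m\neq0$.

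Write $t=a+\beta(ad\,b)(c)$, where $\beta(y)=-\sum_{i\ge1}B_iy^{i-1}/i!$. Let $\xi=ad(a)^{m-1}(c)$ and $\epsilon=\epsilon_{m+1}$, so that $\epsilon'=\epsilon+ad(\xi)$ kills $a$. Reducing (Z2) modulo $L^2$ shows that $\sigma_m-\epsilon\in F^2$. Let $\chi$ be its symbol, taken degree by degree. By (Z2),
$$(\sigma_m-\epsilon)(t)=[t,\psi_m(t,c)-\xi]-\epsilon'(t).$$
Modulo $L^3$, this reads
$$[a,\chi]=\Bigl[a,\ \psi^{(2)}+\sum_{i=0}^{m-2}ad(a)^i\bigl[\beta(ad\,b)c,\ ad(a)^{m-2-i}c\bigr]\Bigr]-D_\xi\bigl(\beta(y)\bigr),$$
where $\psi^{(2)}$ is the part of $\psi_m(a,c)$ that is quadratic in $c$. The mould $\psi^{(2)}$ has polynomial degree $j:=m-2$, and
$$D_\xi(\beta(y))=\beta(y_1+y_2)(x_1^{m-1}-x_2^{m-1}).$$
Summing the geometric progression, we find that the part of $\chi$ of polynomial degree $2j$ is
$$-\frac{B_{m-1}}{(m-1)!}\sum_{i\in\mathbb Z/3}y_i^{\,j}\ \frac{x_{i-1}^{m-1}-x_{i+1}^{m-1}}{x_i},\qquad p_0=-p_1-p_2.\tag{2.2.1}$$

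Let $\Omega=\partial_{x_1}\partial_{y_2}-\partial_{y_1}\partial_{x_2}$. The linear form $\Omega^j$ on polynomials of degree $2j$ is invariant under $\mathfrak{sl}_2$ and under cyclic permutation of $p_0,p_1,p_2$. Its value on the summand $i=1$ is $-(m-1)(j!)^2$. Since $B_{m-1}\ne0$, it does not vanish on (2.2.1).

On the other hand, (2.2.1) is the sum of $\theta_m$ and the symbol of the degree $2m$ part of $g_m$. That part lies in $\mathfrak u\cap F^2$, so $\Omega^j$ kills its symbol by (2.1.3) and (2.1.4). Thus $\theta_m\ne0$. ◇

## §3. The homology of the mould Lie algebra

### §3.1. Comparison with the Steinberg module

Write $H_j(T)_r$ for the rank $r$ part of the homology of $T$. In rank $r$, the Chevalley–Eilenberg complex begins with
$$\Lambda^rT_1\longrightarrow T_2\otimes\Lambda^{r-2}T_1\longrightarrow(T_3\otimes\Lambda^{r-3}T_1)\oplus(\Lambda^2T_2\otimes\Lambda^{r-4}T_1).\tag{3.1.1}$$
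Let $G_r=GL_r(\mathbb Z)$. It acts on the Steinberg module $St_r$ of $\mathbb Q^r$, taken with complex coefficients, and on $P_r={\rm Sym}(\mathbb C^r\otimes\mathbb C^2)$.

**Proposition 3.1.** *For $r\ge2$ and $i=0,1$, we have $H_{r-i}(T)_r\simeq{\rm Ext}^i_{G_r}(St_r,P_r)$, compatibly with the polynomial degree and with $\mathfrak{sl}_2$.*

**Proof.** By [BMPSW], there is an exact sequence
$$M_2\to M_1\to M_0\to St_r\to0$$
of the following form. The module $M_i$ is spanned by symbols $[v_1,\ldots,v_{r+i}]$. These are antisymmetric in the $v_j$, independent of their signs, and zero if the $v_j$ do not span $\mathbb Q^r$. The differential is the alternating sum of omissions. In each generator, $v_1,\ldots,v_r$ is a basis of $\mathbb Z^r$, and the additional vectors are:

- for $M_1$, either $v_1+v_2$ or $v_1+v_2+v_3$;
- for $M_2$, either the pair $v_1+v_2,\ v_1+v_3$ or the pair $v_1+v_2,\ v_3+v_4$.

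Each kind of generator forms one orbit with finite stabilizers, so the $M_i$ are projective over $\mathbb C[G_r]$.

An equivariant map $M_i\to P_r$ is given by one polynomial for each kind of generator, having the symmetries of that generator. Thus ${\rm Hom}_{G_r}(M_0,P_r)=\Lambda^rT_1$. A map on $M_1$ is a pair $(\alpha,\gamma)$. Here $\alpha(p_0,p_1,p_2;\ldots)$ lies in $T_2\otimes\Lambda^{r-2}T_1$, and $\gamma(p_0,p_1,p_2,p_3;\ldots)$ is even and totally antisymmetric in four vectors of sum zero. We suppress the remaining variables, in which both functions are antisymmetric and separately even.

A generator of $M_2$ of the first kind can be written $[v,p_0,p_1,p_2,p_3,\ldots]$ with $v=p_0+p_1=-p_2-p_3$. The cocycle condition on it is $\gamma+B=0$, where
$$B(p_0,p_1,p_2,p_3)=\alpha(v,p_2,p_3;p_0)-\alpha(v,p_2,p_3;p_1)+\alpha(-v,p_0,p_1;p_2)-\alpha(-v,p_0,p_1;p_3).$$
So $\alpha$ determines $\gamma$, and a suitable $\gamma$ exists exactly when $B$ is totally antisymmetric. Since $B$ is already antisymmetric in $p_0,p_1$, this is equivalent to
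$$B(p_0,p_1,p_2,p_3)+B(p_1,p_2,p_3,p_0)=0.$$
By (2.1.1), this says that the first component of $\partial\alpha$ in (3.1.1) vanishes.

A generator of the second kind contains two triples $(p_i)$ and $(p'_i)$, each of sum zero. The cocycle condition on it is
$$\sum_{i\in\mathbb Z/3}\alpha(p'_0,p'_1,p'_2;p_i,p_{i+1})=\sum_{i\in\mathbb Z/3}\alpha(p_0,p_1,p_2;p'_i,p'_{i+1}).$$
By (2.1.1), $\{f,g\}=-\sum_i(f\wedge g)(p_i,p_{i+1})$ for $f,g\in T_1$. So this condition says that the second component of $\partial\alpha$ vanishes.

The same formula shows that the $\alpha$-part of the coboundary of an element of $\Lambda^rT_1$ is, up to sign, its boundary in (3.1.1). Thus cocycles correspond to cycles, and coboundaries to boundaries. ◇

### §3.2. A vanishing theorem

Fix an even $w\ge12$. Let $h_j(r,N)$ be the number of independent vectors of type $(w,N)$ in $H_j(T)_r$. Define $h_j^+(r,N)$ in the same way for $T^+$. The central element $1$ has rank 1 and degree 2, so (2.1.2) gives
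$$h_j(r,N)=h_j^+(r,N)+h_{j-1}^+(r-1,N-1).\tag{3.2.1}$$
Let $V_\lambda$ be the irreducible $GL_r$-module of highest weight $\lambda$. Cauchy's decomposition of $P_r$ and Proposition 3.1 give, for $i=0,1$ and $N\ge r$,
$$h_{r-i}(r,N)=\dim{\rm Ext}^i_{G_r}(St_r,V_\lambda),\qquad\lambda=(w-2+N-r,\ N-r,\ 0,\ldots,0).\tag{3.2.2}$$

**Lemma 3.2.** *For even $N\ge6$, we have*

*(i) $h_1(2,N-2)=0$;*

*(ii) $h_3(3,N)\le s_w$;*

*(iii) $h_3(4,N)\le h_2(3,N-1)$.*

The proof is given in the Appendix.

**Theorem 3.3.** *For even $w\ge12$ and even $N\ge6$, the spaces $H_3(T^+)_3$ and $H_3(T^+)_4$ contain no non-zero vector of type $(w,N)$.*

**Proof.** Brackets of three or more elements of $E$ lie in $F^3$. Hence the quadratic part of a relation is a cycle in $\Lambda^2T_1^+$. There are no boundaries in this space, so $h_2^+(2,N-1)\ge s_w$ by (P1). Then (3.2.1) and Lemma 3.2 (ii) give $h_3^+(3,N)=0$.

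By (3.2.1) and (i), we have $h_2^+(3,N-1)=h_2(3,N-1)$. Then (3.2.1) and (iii) give $h_3^+(4,N)=0$. ◇

## §4. The new relations

### §4.1. Proof of Theorem A

By Lemmas 2.1 and 2.2 and by (2.1.3), we have $[z_m,\mathfrak u]\subset[\mathfrak u,\mathfrak u]$. So $z_m$ acts trivially on $\mathfrak u/[\mathfrak u,\mathfrak u]$, and every class $z_m\cdot r$ has zero quadratic part.

The class $z_m\cdot r_{f,d}$ has type $(w,m+d)$, and vectors of different types are independent. We therefore fix $w$ and an even $N\ge6$, and suppose that
$$\sum_mz_m\cdot r_m=0\quad\text{in }H_2(\mathfrak u),\qquad r_m=r_{f_m,N-m},$$
where $m$ is odd and $3\le m\le N-3$. We must show that every $f_m$ is zero.

Represent $r_m$ by a cycle $\hat r_m\in\Lambda^2\mathfrak u$ of the same type. Let $\mathfrak g\subset\mathfrak d$ be the Lie algebra generated by $\mathfrak u$ and the $z_m$. In $\Lambda^*\mathfrak g$ we have $\partial(z_m\wedge\hat r_m)=\pm\,ad(z_m)\hat r_m$, with a sign independent of $m$. By hypothesis, there is therefore an element $y\in\Lambda^3\mathfrak u$ of type $(w,N)$ such that
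$$Y=\sum_mz_m\wedge\hat r_m+y$$
is a cycle.

Give $\Lambda^*\mathfrak g$ the filtration induced by $F$. Since $\mathfrak g$ has no element of degree 2, Lemma 2.1 embeds the associated graded complex in $\Lambda^*T^+$.

The rank 3 part of $Y$ is a cycle of type $(w,N)$ in $\Lambda^3T_1^+$. There are no boundaries in this space, so it vanishes by Theorem 3.3. Thus $Y$ has filtration at least 4. The same holds for each $z_m\wedge\hat r_m$, and hence for $y$.

The rank 4 part of $Y$ is then a cycle, namely
$$Y_4=\sum_m\theta_m\otimes q(r_m)+y_4\ \in\ T_2\otimes\Lambda^2T_1^+.$$
By (2.1.3), $y_4$ lies in $\{T_1,T_1\}\otimes\Lambda^2T_1^+$. By Theorem 3.3, $Y_4$ is the boundary of an element of $\Lambda^4T_1^+$, so it lies in the same subspace.

The $\theta_m$ are non-zero invariants of distinct degrees, by Lemma 2.2. By (2.1.4), they are linearly independent modulo $\{T_1,T_1\}$. Therefore $q(r_m)=0$ for every $m$, and $f_m=0$ by (P1).

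There are $N/2-2$ values of $m$ for each $N$, which gives the sum (0.1). The new classes are independent of Pollack's, because $q$ kills the former and is injective on the span of the latter. The asymptotic formulas follow from $s_w=w/12+O(1)$. ◇

**Corollary of Theorem A.** *As $n\to\infty$ through even values, the kernel of $q:H_2(\mathfrak u)_n\to\Lambda^2E$ contains a proportion $1-O(1/n)$ of the irreducible summands of $H_2(\mathfrak u)_n$. In particular $\mathfrak u$ has no quadratic presentation, even if terms of higher length are allowed in the relations.*

**Proof.** The degree $n$ part of $\Lambda^2E$ has $O(n^2)$ irreducible summands, whereas the kernel has at least (0.1). ◇

### §4.2. Proof of Theorem B

In Hilbert series we count degree $2j$ by $s^j$. The generators have the series
$$E(s)=\frac{s(1+s)}{(1-s)^2}-s.$$
Pollack's relations have the series
$$C(s)=\frac s{1-s}\sum_w(w-1)s_w\,s^{w/2}=\frac{s^7}{(1-s)(1-s^2)(1-s^3)}\Bigl(11+\frac{4s^2}{1-s^2}+\frac{6s^3}{1-s^3}\Bigr).$$

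*A lower bound for $\mathfrak p$.* Let $H(s)$ be the Hilbert series of $\mathcal U\mathfrak p$. The Golod–Shafarevich inequality states that $(1-E+C)H\ge1$ coefficientwise. So $H$ diverges at every $s\in(0,1)$ where $1-E(s)+C(s)<0$.

*An upper bound for $\mathfrak u$.* We exhibit non-overlapping leading words, following Anick ([An]). Put $A=E_4\oplus E_6$ and $B=\bigoplus_{k\ge8}E_k$, and choose homogeneous bases. Order the words of a given degree first by increasing length. Break ties lexicographically by their pattern of $A$'s and $B$'s, with $A$ first, and then lexicographically by their letters. The *leading word* of a homogeneous element is its first word in this order. The order is compatible with multiplication.

For each $w$ with $s_w\ne0$, choose one eigenform $f$. Let $R$ be the sum of the families generated by the corresponding $r_{f,d}$ with $2\le d\le6$. These have degree at least 14, so they contain no word of pattern $AA$. Families of equal degree are non-isomorphic, so by (P2) the projection $R\to A\otimes B$ is injective. In each degree $n$, we obtain $\dim R_n$ leading words of pattern $AB$.

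Let $\Delta$ be the cusp form of weight 12, and let $Z$ be the module generated by the relation $\tilde z_3(r_{\Delta,2})$ of degree 20. It contains no word of length less than 3, and none of pattern $AAA$.

Consider the components in $E_4\otimes(E_4\otimes E_{12})$. By (P2) and (Z3), the component of $Z$ is non-zero and lies in $E_4\otimes{\rm Sym}^8$. In particular $Z$ is irreducible of dimension 11. The only family of $R$ in degree 16 is a copy of ${\rm Sym}^{10}$, so the component of any element of $A\cdot R$ lies in $E_4\otimes{\rm Sym}^{10}$.

It follows that $Z\oplus(A\cdot R)_{20}$ projects injectively to $A\otimes A\otimes B$. This gives 11 more leading words, of pattern $AAB$, none of which contains one of the previous ones. The generating series of all our leading words is
$$W(s)=11s^{10}+(s+s^2+s^3+s^4+s^5)\Bigl(11s^6+\frac{s^8(15-13s)}{(1-s)^2}\Bigr).$$

The algebra $\mathcal U\mathfrak u$ is spanned by the words containing none of these. Cut a word after each letter of $B$. A forbidden word can then occur only at the end of a piece, and at most one occurs there. Writing $A(s)=3s^2+5s^3$ and $B(s)=E(s)-A(s)$, the permitted words therefore have the series
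$$\frac1{1-A}\Bigl(1-\frac{B-W}{1-A}\Bigr)^{-1}=\frac1{1-E+W}.$$
The series $(B-W)/(1-A)$ counts the permitted pieces, so it has non-negative coefficients. Hence the Hilbert series of $\mathcal U\mathfrak u$ converges at every $s\in(0,1)$ where $A(s)<1$ and $1-E(s)+W(s)>0$.

*Comparison.* At $s_0=1.61^{-2}\approx0.3857876$ we have $A(s_0)<0.74$ and, to five decimal places,
$$E(s_0)=1.03134,\qquad C(s_0)=0.03114,\qquad W(s_0)=0.03147.$$
Thus $1-E+C<0<1-E+W$ in a neighbourhood of $s_0$. This proves the statement for the enveloping algebras. By the Poincaré–Birkhoff–Witt product formula, the Hilbert series of a graded Lie algebra and of its enveloping algebra converge at the same points of $(0,1)$. This proves the statement for $\mathfrak u$ and $\mathfrak p$. ◇

## Appendix: Proof of Lemma 3.2

The method is Harder's; see [BHHM] for $SL_3(\mathbb Z)$. We use the following standard facts.

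**(a)** The boundary of the Borel–Serre bordification has the homotopy type of the Tits building ([BoS]). Hence ${\rm Ext}^i_{G_r}(St_r,V)=H_c^{r-1+i}(G_r,V)$. There is an exact sequence
$$H_\partial^{q-1}\to H_c^q\to H^q\to H^q_\partial,$$
and a spectral sequence $E_1^{p,q}=\bigoplus_QH^q(Q,V)\Rightarrow H_\partial^{p+q}$. Here $Q$ runs through the standard parabolic subgroups of $G_r$ with $p+2$ blocks, and $d_1$ is the alternating sum of restrictions. We index $Q$ by its block sizes.

**(b)** The image $H^q_!$ of $H_c^q\to H^q$ is zero if $V$ is irreducible and not self-dual as an $SL_r$-module. Indeed, its classes are represented by square-integrable harmonic forms, and [BW, II.6.12] applies.

**(c)** $H^1(G_3,V)=0$ for every algebraic representation $V$ ([BaMS]).

**(d)** Let $\rho=(r-1,\ldots,1,0)$. An *arrangement* for $Q$ is a distribution $\ell$ of the entries of $\lambda+\rho$ into the blocks of $Q$, decreasing within each block. Its *length* $|\ell|$ is its number of inversions. Let $M$ be the Levi subgroup of $Q$. By Kostant's theorem ([K]) and the Hochschild–Serre spectral sequence, $H^q(Q,V_\lambda)$ is built from subquotients of the spaces $H^{q-|\ell|}(M,V_{\ell-\rho})$.

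An arrangement contributes only if $-1$ acts trivially in each block. So a block of size 1 in position $i$ must have its entry congruent to $r-i$ modulo 2. A block of size 2 must have entries of opposite parity. If those entries are not consecutive, the block has cohomology only in degree 1. If they are consecutive, it carries a power $\det^j$; it then has cohomology only in degree 0, and none if $j$ is odd.

We also use a remark on restrictions. Suppose that a class on $Q$ is inflated from a class $x$ on $M$, through the arrangement of length 0. If its restriction to a parabolic subgroup $Q'\subset Q$ vanishes, then $x$ vanishes on $Q'\cap M$. To see this, restrict to $Q'\cap M$ and project $V$ onto the $M$-submodule generated by its highest weight vector.

From now on, put $A=w+N-3$ and $B=N-2$. Then $A$ is odd, $B\ge4$ is even, and $A-B=w-1\ge11$.

**Proof of (i).** By duality, $H_c^2(G_2,V)$ is a quotient of the $SL_2(\mathbb Z)$-coinvariants of $V\simeq{\rm Sym}^{w-2}$. These are zero.

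**Proof of (ii).** Here $\lambda+\rho=(A,B,0)$. Since $A\ne2B$, the module is not self-dual. So $h_3(3,N)=\dim H_c^2\le\dim H^1_\partial$, by (a) and (b).

The arrangement $(A|B|0)$ fails the parity condition, so $E_1^{1,0}=0$. The admissible arrangements with two blocks, with their lengths as subscripts, are
$$(AB|0)_0,\qquad(A0|B)_1,\qquad(B|A0)_1,\qquad(0|AB)_2.$$
Only the first contributes in degree 1. So $E_1^{0,1}$ is inflated from $H^1(G_2,{\rm Sym}^{w-2}\otimes\det^{N-3})$. By the remark on restrictions, the kernel of $d_1$ lies in the subspace $H^1_!$. This has dimension $s_w$, by the Eichler–Shimura theorem.

**Proof of (iii).** Here $\lambda+\rho=(A,B,1,0)$. Since $A-B\ne1$, the module is not self-dual, and $h_3(4,N)=\dim H_c^4\le\dim H^3_\partial$. The arrangements that satisfy the parity conditions are the following.

| Blocks | Arrangements and lengths |
|---|---|
| $1,1,1,1$ | $(A\vert B\vert 1\vert 0)_0,\ (A\vert 0\vert 1\vert B)_3,\ (1\vert B\vert A\vert 0)_3,\ (1\vert 0\vert A\vert B)_4$ |
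| $2,1,1$ | $(AB\vert 1\vert 0)_0,\ (B1\vert A\vert 0)_2,\ (A0\vert 1\vert B)_3,\ (10\vert A\vert B)_4$ |
| $1,2,1$ | $(A\vert B1\vert 0)_0,\ (A\vert 10\vert B)_2,\ (1\vert AB\vert 0)_2,\ (1\vert A0\vert B)_3$ |
| $1,1,2$ | $(A\vert B\vert 10)_0,\ (A\vert 0\vert B1)_2,\ (1\vert B\vert A0)_3,\ (1\vert 0\vert AB)_4$ |
| $2,2$ | $(AB\vert 10)_0,\ (A0\vert B1)_2,\ (B1\vert A0)_2,\ (10\vert AB)_4$ |
| $3,1$ | $(AB1\vert 0)_0,\ (A10\vert B)_2$ |
| $1,3$ | $(A\vert B10)_0,\ (1\vert AB0)_2$ |

The first row has no arrangement of length 1, so $E_1^{2,1}=0$.

In the next three rows, a contribution in degree 2 would require length 2 and consecutive entries in the block of size 2. The only candidate is $(A|10|B)$. Its middle block carries $\det^{-1}$, so it contributes nothing. Hence $E_1^{1,2}=0$.

The arrangements with blocks $2,2$ contribute in degree 1 or in degrees $\ge4$. Hence $H^3(Q_{2,2},V)=0$.

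By (c), the arrangements of length 2 in the last two rows contribute nothing in degree 3. So an element of $E_1^{0,3}$ is inflated from a pair
$$x\in H^3(G_3,V'),\qquad y\in H^3(G_3,V''),$$
where $V'=V_{(w+N-6,\,N-4,\,0)}$ belongs to $Q_{3,1}$ and $V''=V_{(N-4,0,0)}$ belongs to $Q_{1,3}$.

For each of these two Levi factors, the Borel subgroup has no $H^2$, because the first row has no arrangement of length 2. By (a) applied to $G_3$, a class of degree 3 that vanishes on both maximal parabolic subgroups therefore lies in $H^3_!$.

Suppose that $(x,y)$ is killed by $d_1$. Since $H^3(Q_{2,2},V)=0$, the class $y$ vanishes on $Q_{1,1,2}$. The other maximal parabolic subgroup of its Levi factor has no $H^3$, as its arrangements are $(A|B1|0)$ and $(A|10|B)$. Thus $y\in H^3_!(G_3,V'')$, and this space is zero by (b).

It follows that $x$ vanishes on both $Q_{2,1,1}$ and $Q_{1,2,1}$, so $x\in H^3_!(G_3,V')$. We conclude that
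$$h_3(4,N)\le\dim H^3_!(G_3,V')\le\dim H^3_c(G_3,V')=h_2(3,N-1),$$
where the last equality comes from (a) and (3.2.2). ◇
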